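\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dr}{\partial}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\bar}{\overline}
\renewcommand{\tilde}{\widetilde}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
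\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\raggedbottom

\title[The Hamilton--Jacobi conjecture for biased and log-concave spins]{The Hamilton--Jacobi conjecture for biased Ising spins and for log-concave spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mourrat conjectured that the limit free energy of a multi-species spin glass is the viscosity solution of a Hamilton--Jacobi equation on a space of paths. We prove this conjecture, for every covariance function, when each species consists of $\pm 1$ spins in an arbitrary external field or of bounded spins with a symmetric log-concave law. The difficulty is that neither the nonlinearity nor the initial condition is convex. We show that both become convex after taking the logarithm of the path. For $\pm 1$ spins, this rests on the concavity of the Parisi functional in the squared field, which was recently used to solve the Hopfield model. We also obtain a new variational formula for the free energy, and we rule out first-order transitions in the temperature.
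\end{abstract}

\maketitle

\section{Introduction}
\label{s.intro}

A multi-species spin glass is a system of $N$ spins that are divided into finitely many groups and interact through a Gaussian Hamiltonian. Let $\cS$ be the finite set of species, and let $(I_{N,s})_{s \in \cS}$ be a partition of $\{1,\ldots,N\}$ such that $|I_{N,s}|/N$ converges to some $\lambda_s > 0$. Under the reference measure $P_N$, the spins are independent, and those in $I_{N,s}$ have a law $\mu_s$ supported in $[-1,1]$. The overlap $R(\sigma,\sigma') \in \R^\cS$ has coordinates $R_s(\sigma,\sigma') := N^{-1} \sum_{i \in I_{N,s}} \sigma_i \sigma_i'$. The Hamiltonian $H_N$ is a centered Gaussian field with
\begin{equation}
\label{e.xi}
\E[H_N(\sigma) H_N(\sigma')] = N \xi(R(\sigma,\sigma')), \qquad \text{where} \quad \xi(x) = \sum_{k \neq 0} c_k x^k \quad \text{and} \quad c_k \ge 0.
\end{equation}
The sum runs over multi-indices $k = (k_s)_{s \in \cS}$, and is assumed to converge on all of $\R^\cS$. We do not assume that $\xi$ is convex. The basic example is the bipartite model, $\xi(x) = x_1 x_2$.

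Let $\cQ$ be the set of right-continuous nondecreasing paths from $[0,1)$ to $\R_+$, and let $\cQ_p := \cQ \cap L^p$. Let $\fR$ be the Ruelle probability cascade whose overlap $\alpha \wedge \alpha'$ is uniform on $[0,1]$; see \cite[Section~4]{CMvector}. Given $\fR$ and $q \in \cQ_\infty^\cS$, let $(z_i(\alpha))_{i \le N}$ be independent centered Gaussian processes, with covariance $q_s(\alpha \wedge \alpha')$ when $i \in I_{N,s}$. For $t \ge 0$, the enriched free energy is
\begin{multline}
\label{e.def.FN}
\bar F_N(t,q) := -\frac 1 N \E \log \iint \exp \Big( \sqrt{2t} H_N(\sigma) - N t \xi(R(\sigma,\sigma)) \\
+ \sqrt 2 \sum_{i=1}^N z_i(\alpha) \sigma_i - N q(1) \cdot R(\sigma,\sigma) \Big) \, \d P_N(\sigma) \, \d \fR(\alpha),
\end{multline}
where $q(1) := \lim_{u \uparrow 1} q(u)$. This function is Lipschitz in $q$ for the $L^1$ norm, uniformly in $N$, and so extends to $\cQ_1^\cS$. The model without the cascade corresponds to $q = 0$. As $N \to \infty$, the function $\bar F_N(0,\cdot)$ converges to
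\begin{equation*}
\psi(q) := \sum_{s \in \cS} \lambda_s \psi_{\mu_s}(q_s), \qquad \text{where} \quad \psi_\mu(q) := - \E \log \iint e^{\sqrt 2 z(\alpha) \tau - q(1) \tau^2} \, \d \mu(\tau) \, \d \fR(\alpha).
\end{equation*}
We denote by $f$ the Lipschitz viscosity solution (see Section~\ref{s.viscosity}) of
\begin{equation}
\label{e.HJ}
\dr_t f - \int_0^1 \xi(\dr_q f) = 0 \quad \text{on } (0,\infty) \times \cQ_2^\cS, \qquad f(0,\cdot) = \psi.
\end{equation}
Mourrat \cite{Mbipartite, Mupper} conjectured that $\bar F_N$ converges to $f$; see also \cite[Question~6.11]{HJbook}. Our main result proves this for the following two kinds of spins.
\begin{itemize}
\item[(A)] \emph{Ising spins in a field}: $\mu = (e^h \delta_1 + e^{-h} \delta_{-1})/(2 \cosh h)$ for some $h \in \R$.
\item[(B)] \emph{Log-concave spins}: $\mu$ is either symmetric or supported in $[0,1]$, it has no atom at $0$, and $\log |\tau|$ has a log-concave density when $\tau$ has law $\mu$.
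\end{itemize}
Class (B) contains every even log-concave density $e^{-V}$ on $[-1,1]$, because $u \mapsto V(e^u) - u$ is then convex. It also contains the uniform law on any subinterval of $[0,1]$.

\begin{theorem}[The Hamilton--Jacobi conjecture]
\label{t.main}
Let $\xi$ be as in \eqref{e.xi}, and suppose that each $\mu_s$ is of kind \textup{(A)} or \textup{(B)}. For every $t \ge 0$ and $q \in \cQ_2^\cS$, we have
\begin{equation*}
\lim_{N \to \infty} \bar F_N(t,q) = f(t,q).
\end{equation*}
\end{theorem}

The two kinds may be mixed in one model, and each species has its own field. Theorem~\ref{t.main} is new already for the bipartite model with biased $\pm 1$ spins in both layers.

The earlier proofs of the conjecture all need $\xi$ or $\psi$ to be convex, or at least one of the two layers of a bipartite model to have a convex initial condition. In case (A), the function $\psi_\mu$ is not convex as soon as $|\tanh h| > 1/\sqrt 3$; see \cite[Section~6]{Mbipartite} and \cite[Exercise~6.7]{HJbook}. It is not convex for the uniform law on $[-1,1]$ either. Indeed, on constant paths $q \ge 1$, Jensen's inequality gives $0 < \psi_\mu(q) \le 1 + \frac 1 2 \log q$, while $\psi_\mu(0) = 0$.

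We replace convexity by a weaker property. A function $g$ on $\cQ_1$ or $\cQ_1^\cS$ is \emph{geometrically convex} if, for all paths $q,r$ and every $\theta \in (0,1)$,
\begin{equation*}
g(q^{1-\theta} r^\theta) \le (1-\theta) g(q) + \theta g(r),
\end{equation*}
where powers and products are taken pointwise. Since $\psi_\mu$ is nondecreasing, it is geometrically convex whenever it is convex.

\begin{theorem}[Geometric convexity of the initial condition]
\label{t.geometric}
If $\mu$ is of kind \textup{(A)} or \textup{(B)}, then $\psi_\mu$ is geometrically convex.
\end{theorem}

This property leads to a variational formula, whose ingredients we now introduce. We write $\la a,b \ra := \sum_s \int_0^1 a_s b_s$, with the convention $0 \log 0 = 0$, and we set
\begin{equation*}
\cA := \{ a \in \cQ^\cS : a_s \le \lambda_s \text{ for every } s \}
\qquad \text{and} \qquad
\psi^\dagger(w) := \sup_{r \in \cQ_2^\cS} \{ \la w, \log r \ra - \psi(r) \}.
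\end{equation*}
Let $\cW$ be the set of $w \in \cQ_2^\cS$ such that $\psi^\dagger(w) < \infty$. For $w \in \cW$ and $a \in \cA$, we define
\begin{equation}
\label{e.def.K}
\cK_{t,q}(w,a) := \la q,a \ra + t \int_0^1 \xi(a) - \la w, \log a \ra + \la w, \log w - \1 \ra - \psi^\dagger(w) \in \R \cup \{+\infty\}.
\end{equation}

\begin{theorem}[A Hopf formula in logarithmic coordinates]
\label{t.formula}
Suppose that $\psi$ is geometrically convex. For every $t \ge 0$ and $q \in \cQ_2^\cS$, we have
\begin{equation}
\label{e.formula}
\lim_{N \to \infty} \bar F_N(t,q) = f(t,q) = \max_{w \in \cW} \, \min_{a \in \cA} \cK_{t,q}(w,a).
\end{equation}
\end{theorem}

Theorem~\ref{t.main} follows at once from Theorems~\ref{t.geometric} and~\ref{t.formula}. The inner minimization in \eqref{e.formula} is a convex problem in $\log a$, whatever the function $\xi$. The next statement exploits this, and shows that the models of Theorem~\ref{t.main} have no first-order transition in the temperature.

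\begin{corollary}[Regularity in the temperature]
\label{c.regular}
Suppose that $\psi$ is geometrically convex. Then $f$ is geometrically convex jointly in $(t,q)$. For every $q \in \cQ_2^\cS$, the function $f(\cdot,q)$ is continuously differentiable on $(0,\infty)$, and $|\dr_t^2 f| \le \xi(1,\ldots,1)/t$ in the sense of distributions.
\end{corollary}

We make no claim about the conjecture for arbitrary laws $\mu_s$, nor about its version for matrix-valued overlaps. The hypothesis of Theorem~\ref{t.formula} is a real restriction. For instance, if $0 < \mu(\{0\}) < 1$, then $\theta \mapsto \psi_\mu(e^\theta)$ is bounded and not constant, so it is not convex.

\subsection*{Proof ideas}
Define the functional
\begin{equation*}
\cJ_{t,q}(q',p) := \psi(q') + \la q - q', p \ra + t \int_0^1 \xi(p).
\end{equation*}
A pair $(q',p) \in \cQ_2^\cS \times \cQ_2^\cS$ is a \emph{critical point} of $\cJ_{t,q}$ if $p = \dr_q \psi(q')$ and $q' = q + t \nabla \xi(p)$. Known results imply that the limit free energy is at least $f$, and that it is a critical value of $\cJ_{t,q}$. As observed in \cite{CIM}, it then suffices to show that no critical value exceeds $f(t,q)$. If $\psi$ is convex, one compares $f$ with the affine solution issued from the tangent to $\psi$ at $q'$.

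A geometrically convex $\psi$ lies instead above a logarithmic tangent, of the form $r \mapsto \la w, \log r \ra + c$ with $w = p q'$. This function is concave, so the solution issued from it is an infimum of affine solutions, indexed by their slopes $a$. The slope $a = p$ is a stationary point of this minimization. Because $\xi$ has nonnegative coefficients, the minimization is convex in $\log a$, and $p$ is therefore a global minimizer.

To prove Theorem~\ref{t.geometric}, we show that the Hessian of $\psi_\mu$ in logarithmic coordinates is diagonally dominant. The main point is to see that $\beta^2 \dr_q \psi_\mu(\beta^2 q)$ increases with $\beta$. For Ising spins, multiplying the path by $\beta^2$ amounts to multiplying the spins by $\beta$ and dividing the field by~$\beta$. The first operation gains a factor of at least $\beta^2$, and we must show that the second loses no more. Here we borrow an idea from the solution of the Hopfield model in \cite{Hopfield}. It is shown in \cite[Lemma~2.4]{Hopfield} that the solution of the Parisi equation is a concave function of the \emph{square} of the field, and this is used there to replace several retained patterns by a single one. We use it to control the drift of the linearized equation, and deduce that the overlap grows at most quadratically in the field. This is exactly the rate needed.

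\subsection*{Related works}
For convex $\xi$, the limit free energy is given by the Parisi formula \cite{Guerra, Pmulti, Talagrand}, which was related to \eqref{e.HJ} in \cite{Mparisi, MP}. The well-posedness of the equation is proved in \cite{ChenXia}. For non-convex $\xi$, the bound $\liminf \bar F_N \ge f$ goes back to \cite{Mbipartite, Mupper}, and the representation of the limit as a critical value to \cite{Chen, CMvector}.

The conjecture was proved for centered $\pm 1$ spins in \cite{CIM}, where the convexity of $\psi$ is established; this convexity was also obtained in \cite{Hoconcave}. Spherical spins are treated in \cite{CMspherical}, and bipartite models with one layer of centered $\pm 1$ spins in \cite{CMperceptron}. Building on \cite{AL}, the existence of the limit for vector spins was shown in \cite{Holimit}. The works closest to ours are \cite{BM}, for $\pm 1$ spins with fields, and \cite{CHI}, for general spins. They show that the free energy \emph{at a fixed empirical measure of the spins} converges to a viscosity solution, and express the full limit as a minimum over this measure. For a non-convex equation, a minimum of solutions need not be a solution, so these results do not identify the limit with $f$. This identification is stated as open in the introduction of \cite{CHI}.

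The diagonal-dominance scheme of Section~\ref{s.scalar} is that of \cite{CIM}, who apply it in linear coordinates at zero field and draw on a monotonicity property from \cite{Pquestion}. Taking logarithms to make a polynomial with nonnegative coefficients convex is the basic device of geometric programming \cite{DPZ}. The representation of solutions with concave initial data is classical in finite dimensions \cite{BardiEvans}.

\subsection*{Organization of the paper}
Theorem~\ref{t.geometric} is proved in Section~\ref{s.scalar}. In Section~\ref{s.HJ}, we construct subsolutions of \eqref{e.HJ} and evaluate them at critical points. Section~\ref{s.limit} collects the probabilistic inputs and derives Theorem~\ref{t.formula} and Corollary~\ref{c.regular}.

\subsection*{Notation}
We write $\1$ for the element of $\cQ^\cS$ that is constant equal to $1$. In Section~\ref{s.scalar}, a subscript $x$ denotes a partial derivative. The constant $C$ may vary from line to line. We use the following properties of $\psi_\mu$, which are the one-spin case of \cite[Lemma~2.1]{CHI}. The function $\psi_\mu$ is $1$-Lipschitz for the $L^1$ norm and Fr\'echet differentiable on $\cQ_2$. Its derivative is a nondecreasing path with values in $[0,1]$, and depends continuously on $q$ for the $L^1$ norm. In particular,
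\begin{equation}
\label{e.gradient.A}
\dr_q \psi(q) \in \cA \qquad \text{for every } q \in \cQ_2^\cS.
\end{equation}

\subsection*{Statement of AI use}
This paper was produced by an AI system.

\section{The one-spin functional}
\label{s.scalar}

In this section, we prove Theorem~\ref{t.geometric}. We first establish two comparison results for the Parisi equation and its linearization, and then apply them to the Hessian of $\psi_\mu$.

\subsection{The Parisi equation and its linearization}

We fix $0 < v_* \le T$. A \emph{datum} is a pair $(\zeta,\phi)$, where $\zeta : [0,T] \to \R_+$ is a right-continuous step function, and $\phi : \R \to \R$ is a smooth convex function whose derivatives of positive order are bounded. To a datum we associate the solutions $\Phi$ on $[0,T] \times \R$ and $G$ on $[0,v_*] \times \R$ of
\begin{alignat}{2}
-\dr_v \Phi & = \Phi_{xx} + \zeta \Phi_x^2, & \qquad \Phi(T,\cdot) & = \phi, \label{e.Phi} \\
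-\dr_v G & = G_{xx} + 2 \zeta \Phi_x G_x, & \qquad G(v_*,\cdot) & = \Phi_x(v_*,\cdot)^2. \label{e.G}
\end{alignat}
Both are explicit. If $\zeta = m$ on $[v,v')$, and $Y$ is Gaussian with mean $x$ and variance $2(v'-v)$, then
\begin{equation}
\label{e.Cole.Hopf}
\Phi(v,x) = \frac 1 m \log \E e^{m \Phi(v',Y)}
\qquad \text{and} \qquad
G(v,x) = \frac{\E [G(v',Y) e^{m \Phi(v',Y)}]}{\E e^{m \Phi(v',Y)}},
\end{equation}
where the first expression means $\E \Phi(v',Y)$ if $m = 0$. It follows that $\Phi$ is convex in $x$, that $G$ is nonnegative and bounded, and that the spatial derivatives of $\Phi$ and $G$ of positive order are bounded.

We call the datum \emph{even} if $\phi$ is even, and we then set $I := [0,\infty)$; the functions $\Phi$ and $G$ are even in $x$ in this case. We call it \emph{monotone} if $\phi$ is nondecreasing, and we then set $I := \R$. In both cases, $\Phi_x \ge 0$ on $I$.

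We will use the maximum principle in the following form. Suppose that $W$ is continuous on $[0,v'] \times I$, grows at most linearly in $x$, and is a classical solution, between the jumps of $\zeta$ and in the interior of $I$, of
\begin{equation}
\label{e.max.principle}
-\dr_v W \ge W_{xx} + b W_x + c W, \qquad \text{where} \quad c \le C \quad \text{and} \quad x b \le C(1+x^2).
\end{equation}
If $W \ge 0$ at $v = v'$ and on the boundary of $I$, then $W \ge 0$ everywhere. Indeed, for $K$ large and every $\ep > 0$, the function $W + \ep e^{K(v'-v)}(1+x^2)$ satisfies \eqref{e.max.principle} strictly. It is positive at $v = v'$, on the boundary of $I$, and for $|x|$ large. Hence there cannot be a largest time at which it vanishes.

\begin{lemma}[Monotonicity in the datum]
\label{l.monotone}
Let $(\zeta,\phi)$ and $(\tilde \zeta, \tilde \phi)$ be two data, both even or both monotone. Then $G_x \ge 0$ on $I$. If moreover $\zeta \le \tilde \zeta$, and $\phi' \le \tilde \phi'$ on $I$, then $G \le \tilde G$ on $[0,v_*] \times \R$.
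\end{lemma}

\begin{proof}
Let $y := \Phi_x$ and $\tilde y := \tilde \Phi_x$. The function $\Gamma := G_x$ solves
\begin{equation*}
-\dr_v \Gamma = \Gamma_{xx} + 2 \zeta y \Gamma_x + 2 \zeta y_x \Gamma.
\end{equation*}
Its terminal value $2 y y_x$ is nonnegative on $I$, and in the even case it vanishes at $x = 0$. Hence $G_x \ge 0$ on $I$.

Next, the difference $d := \tilde y - y$ solves
\begin{equation*}
-\dr_v d = d_{xx} + 2 \tilde \zeta \tilde y \, d_x + 2 \tilde \zeta y_x d + 2 (\tilde \zeta - \zeta) y y_x.
\end{equation*}
The last term and the terminal value are nonnegative on $I$, and in the even case $d$ vanishes at $x = 0$. Hence $\tilde y \ge y \ge 0$ on $I$.

Finally, $D := \tilde G - G$ solves
\begin{equation*}
-\dr_v D = D_{xx} + 2 \tilde \zeta \tilde y D_x + 2 (\tilde \zeta \tilde y - \zeta y) G_x, \qquad D(v_*,\cdot) = (\tilde y^2 - y^2)(v_*,\cdot).
\end{equation*}
The last term in the equation and the terminal value are nonnegative on $I$. In the even case they are even functions, so in both cases they are nonnegative on $\R$. The maximum principle on $\R$ gives $D \ge 0$.
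\end{proof}

\subsection{Dependence on the squared field}

Part (1) of the next lemma says that $\Phi$ is a concave function of $x^2$. It is taken from \cite[Lemma~2.4]{Hopfield}, and we recall the short argument. Part (2) is the consequence that we need.

\begin{lemma}[At most quadratic growth of the overlap]
\label{l.squared}
Suppose that $\phi$ equals $\log \cosh$ up to an additive constant.
\begin{enumerate}
\item We have $x \Phi_{xx} \le \Phi_x$ for $x \ge 0$.
\item For every $\beta \ge 1$ and $h \in \R$, we have $G(0,h) \le \beta^2 G(0,h/\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\omega := -\Phi_{xxx}$ solves $-\dr_v \omega = \omega_{xx} + 2 \zeta \Phi_x \omega_x + 6 \zeta \Phi_{xx} \omega$. It vanishes at $x = 0$, and its terminal value $2 \tanh x / \cosh^2 x$ is nonnegative for $x \ge 0$. Thus $\Phi_{xx}$ is nonincreasing on $[0,\infty)$. Since $\Phi_x(v,0) = 0$, part (1) follows.

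We set $b := 2 \zeta \Phi_x$ and $W := 2G - x G_x$, so that $W_x = G_x - x G_{xx}$ and $W_{xx} = - x G_{xxx}$. By \eqref{e.G}, we have for $x > 0$ that
\begin{align*}
-\dr_v W & = W_{xx} + b W_x + 2 G_{xx} + (b - x b_x) G_x \\
& = W_{xx} + \Big( b - \frac 2 x \Big) W_x + \Big( \frac 2 x + b - x b_x \Big) G_x.
\end{align*}
The last term is nonnegative, by part (1) and Lemma~\ref{l.monotone}. The drift $b - 2/x$ is singular, but it satisfies the one-sided bound in \eqref{e.max.principle}. On the boundary, we have $W(v,0) = 2 G(v,0) \ge 0$. At the terminal time, part (1) gives
\begin{equation*}
W(v_*,x) = 2 \Phi_x \, (\Phi_x - x \Phi_{xx})(v_*,x) \ge 0 \qquad (x \ge 0).
\end{equation*}
Therefore $W \ge 0$ for $x \ge 0$, which means that $x \mapsto G(0,x)/x^2$ is nonincreasing on $(0,\infty)$. Since $G$ is even and nonnegative, this proves part (2).
\end{proof}

\subsection{Geometric convexity}

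\begin{proof}[Proof of Theorem~\ref{t.geometric}]
In case (A), let $\nu$ be the uniform law on $\{-1,1\}$, and let $h$ be the field. In case (B), let $\nu := \mu$ and $h := 0$. We fix $0 = m_0 < m_1 < \cdots < m_{n+1} = 1$, and consider the paths
\begin{equation}
\label{e.step}
q = \sum_{i=0}^n q_i \1_{[m_i,m_{i+1})}, \qquad 0 < q_0 < \cdots < q_n.
\end{equation}

\emph{Step 1: the gradient.} Let $\Delta_i := m_{i+1} - m_i$ and $T > q_n$. We consider the datum
\begin{equation*}
\zeta(v) := \sum_{i=0}^n \Delta_i \1_{\{v \ge q_i\}}, \qquad \phi(x) := \log \int e^{x \tau - T \tau^2} \, \d \nu(\tau),
\end{equation*}
which is even or monotone. On $[q_n,T]$, we have $\Phi(v,x) = \log \int e^{x\tau - v \tau^2} \d \nu(\tau)$, so the choice of $T$ is irrelevant. The recursive computation of cascade averages \cite[Theorem~5.25]{HJbook} gives
\begin{equation*}
\psi_\mu(q) = - \Phi(0,h) + \log \cosh h.
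\end{equation*}
By \eqref{e.Cole.Hopf}, this is a smooth function of $(q_0,\ldots,q_n)$. Let $U_i(q)$ be the value $G(0,h)$ obtained with $v_* = q_i$. We claim that
\begin{equation}
\label{e.gradient}
\dr_{q_i} \psi_\mu(q) = \Delta_i U_i(q).
\end{equation}
To see this, let $\zeta^\ep$ and $\Phi^\ep$ correspond to the path in which $q_i$ is replaced by $q_i + \ep$. The difference $D := \Phi - \Phi^\ep$ vanishes at time $T$ and solves
\begin{equation*}
-\dr_v D = D_{xx} + \zeta^\ep (\Phi_x + \Phi^\ep_x) D_x + \Delta_i \1_{[q_i,q_i+\ep)}(v) \, \Phi_x^2.
\end{equation*}
As $\ep \downarrow 0$, the function $\Phi_x^\ep$ converges uniformly to $\Phi_x$. The Feynman--Kac formula then gives $D(0,h)/\ep \to \Delta_i G(0,h)$, which is \eqref{e.gradient}.

\emph{Step 2: the off-diagonal derivatives.} Let $j \neq i$. Increasing $q_j$ lowers $\zeta$, and changes neither $\phi$ nor $v_* = q_i$. By Lemma~\ref{l.monotone},
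\begin{equation}
\label{e.off.diagonal}
\dr_{q_j} U_i \le 0.
\end{equation}

\emph{Step 3: dilation of the path.} We show that for every $\beta \ge 1$,
\begin{equation}
\label{e.dilation}
\beta^2 U_i(\beta^2 q) \ge U_i(q).
\end{equation}
Let $\Phi^\beta$ and $G^\beta$ be the functions attached to the path $\beta^2 q$, with $\beta^2 T$ and $\beta^2 q_i$ in place of $T$ and~$v_*$. The rescaled functions $\tilde \Phi(v,x) := \Phi^\beta(\beta^2 v, \beta x)$ and $\tilde G(v,x) := \beta^2 G^\beta(\beta^2 v, \beta x)$ solve \eqref{e.Phi} and \eqref{e.G} for the datum $(\zeta, \tilde \phi)$, where
\begin{equation*}
\tilde \phi(x) := \log \int e^{x \beta \tau - T (\beta \tau)^2} \, \d \nu(\tau).
\end{equation*}
Thus \eqref{e.dilation} is the inequality $\tilde G(0,h/\beta) \ge G(0,h)$.

In case (A), the functions $\tilde \Phi/\beta$ and $\tilde G/\beta^2$ are those associated with the datum $(\beta \zeta, \tilde \phi/\beta)$. We have $\beta \zeta \ge \zeta$, and $\tilde \phi'(x)/\beta = \tanh(\beta x) \ge \phi'(x)$ for $x \ge 0$. Lemmas~\ref{l.monotone} and~\ref{l.squared} therefore yield
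\begin{equation*}
\tilde G(0,h/\beta) \ge \beta^2 G(0,h/\beta) \ge G(0,h).
\end{equation*}

In case (B), we have $h = 0$, so by Lemma~\ref{l.monotone} it suffices to check that $\tilde \phi' \ge \phi'$ on $I$. We fix $x \in I$, and let $\rho$ be the density of $\log|\tau|$. Then
\begin{equation*}
\phi'(x) = \frac{\int g(e^u) k(e^u) \rho(u) \, \d u}{\int k(e^u) \rho(u) \, \d u}.
\end{equation*}
Here $g(y) = y \tanh(xy)$ and $k(y) = e^{-Ty^2} \cosh(xy)$ if $\mu$ is symmetric, while $g(y) = y$ and $k(y) = e^{xy - Ty^2}$ if $\mu$ is supported in $[0,1]$. In both cases, $g$ is nondecreasing on $\R_+$ and $k$ is positive. The same formula gives $\tilde \phi'(x)$ when $\rho$ is replaced by $\tilde \rho := \rho(\cdot - \log \beta)$. Hence $\tilde \phi'(x) - \phi'(x)$ is a positive multiple of
\begin{equation*}
\iint_{u < u'} \big( g(e^{u'}) - g(e^u) \big) k(e^u) k(e^{u'}) \big( \rho(u) \tilde \rho(u') - \tilde \rho(u) \rho(u') \big) \, \d u \, \d u'.
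\end{equation*}
The last factor is nonnegative because $\rho$ is log-concave. This proves \eqref{e.dilation}.

\emph{Step 4: conclusion.} We view $\psi_\mu$ as a function of the variables $\ell_i := \log q_i$, on the convex set $\{\ell_0 < \cdots < \ell_n\}$, and denote its Hessian by $M$. By \eqref{e.gradient}, we have $\dr_{\ell_i} \psi_\mu = \Delta_i q_i U_i(q)$. So \eqref{e.off.diagonal} and \eqref{e.dilation} give
\begin{equation*}
M_{ij} \le 0 \quad (j \neq i) \qquad \text{and} \qquad \sum_j M_{ij} = \Delta_i q_i \, \frac{\d}{\d \theta} \Big|_{\theta = 0} e^\theta U_i(e^\theta q) \ge 0.
\end{equation*}
Since $M$ is symmetric, for every vector $y$ we have
\begin{equation*}
y \cdot M y = \sum_i y_i^2 \sum_j M_{ij} - \frac 1 2 \sum_{i \neq j} M_{ij} (y_i - y_j)^2 \ge 0.
\end{equation*}
This proves the geometric convexity among paths of the form \eqref{e.step}. Any two elements of $\cQ_1$ can be approximated in $L^1$ by such paths, with common breakpoints. Their weighted geometric means then converge in $L^1$ as well, and the theorem follows from the continuity of $\psi_\mu$.
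\end{proof}

\section{Lower bounds on the viscosity solution}
\label{s.HJ}

We show in this section that $f(t,q) \ge \min_\cA \cK_{t,q}(w,\cdot)$ for every $w \in \cW$. We then show that, when $\psi$ is geometrically convex, every critical value of $\cJ_{t,q}$ is one of these lower bounds.

\subsection{Viscosity solutions}
\label{s.viscosity}

We follow \cite{ChenXia}, in the multi-species form used in \cite{CIM}. Let $\cQ^*$ be the set of $\kappa \in L^2([0,1);\R^\cS)$ such that $\la \kappa, r \ra \ge 0$ for every $r \in \cQ_2^\cS$. The nonlinearity in \eqref{e.HJ} is extended to a Lipschitz function $\sfH$ on $L^2([0,1);\R^\cS)$ with the following two properties:
\begin{equation}
\label{e.H}
\begin{aligned}
& \sfH(\kappa) \le \sfH(\kappa') && \text{if } \kappa' - \kappa \in \cQ^*, \\
& \sfH(p) = \textstyle \int_0^1 \xi(p) && \text{if } p \in \cQ^\cS \text{ and } \textstyle \sum_s p_s \le 1.
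\end{aligned}
\end{equation}
A continuous function $g$ is a subsolution if $\dr_t \varphi - \sfH(\dr_q \varphi) \le 0$ at every local maximum of $g - \varphi$ in $(0,\infty) \times \cQ_2^\cS$, for every smooth test function $\varphi$. Supersolutions satisfy the reverse inequality at local minima, and a solution is both. We use two results of \cite[Section~3 and Theorem~4.7]{ChenXia}. First, \eqref{e.HJ} has a unique Lipschitz solution $f$. Second, the comparison principle holds: if a Lipschitz subsolution lies below a Lipschitz supersolution at $t = 0$, then it does so at all times.

\begin{lemma}[Differentiable sub- and supersolutions]
\label{l.classical}
Let $g$ be a Lipschitz function on $\R_+ \times \cQ_2^\cS$. Suppose that for every $t > 0$ and $q \in \cQ_2^\cS$, there exist $\gamma \in \R$ and $p \in \cA$ such that, for all $t' \in \R$ and $r \in \cQ_2^\cS$,
\begin{equation}
\label{e.directional}
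g(t + \theta t', q + \theta r) = g(t,q) + \theta \big( \gamma t' + \la p,r \ra \big) + o(\theta) \qquad (\theta \downarrow 0).
\end{equation}
If $\gamma \le \int_0^1 \xi(p)$ at every point, then $g$ is a subsolution. If $\gamma \ge \int_0^1 \xi(p)$ at every point, then $g$ is a supersolution.
\end{lemma}

\begin{proof}
At a local maximum of $g - \varphi$, the expansion \eqref{e.directional} gives $\dr_t \varphi = \gamma$ and $\dr_q \varphi - p \in \cQ^*$. By \eqref{e.H}, we deduce that $\sfH(\dr_q \varphi) \ge \int_0^1 \xi(p)$. At a local minimum, we get $p - \dr_q \varphi \in \cQ^*$ and the opposite inequality.
\end{proof}

\subsection{A family of subsolutions}

In this subsection, the laws $\mu_s$ are arbitrary. We fix $w \in \cW$ and set
\begin{equation*}
c(a) := - \la w, \log a \ra + \la w, \log w - \1 \ra - \psi^\dagger(w),
\end{equation*}
so that $\cK_{t,q}(w,a) = \la q,a \ra + t \int_0^1 \xi(a) + c(a)$. The set $\cA$ is compact in $L^2$, by Helly's theorem. The function $c$ is finite at the constant path $\lambda$, and it is lower semicontinuous on $\cA$ by Fatou's lemma, since $-w \log a \ge 0$. The minimum of $\cK_{t,q}(w,\cdot)$ over $\cA$ is thus finite and attained.

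We first compare this minimum with $\psi$ at $t = 0$. The natural choice $a = w/r$ need not belong to $\cA$, and the next proof deals with this point.

\begin{lemma}[The initial inequality]
\label{l.initial}
For every $r \in \cQ_2^\cS$, we have $\min_{a \in \cA} \{ \la r,a \ra + c(a) \} \le \psi(r)$.
\end{lemma}

\begin{proof}
We divide $[0,1)$ into $n$ intervals of equal length, and let $w^n$ and $r^n$ be the local averages of $w$ and $r$ on these intervals. Let $a^n$ minimize
\begin{equation*}
a \mapsto \la r^n, a \ra - \la w^n, \log a \ra
\end{equation*}
among the elements of $\cA$ that are constant on each interval. For each species, $w^n_s$ can only vanish on an initial segment, and we may take $a^n_s = 0$ there. Elsewhere, $a_s^n$ is positive. We define $\rho := w^n/a^n$, with $\rho := 0$ where $w^n$ vanishes. The gradient of the objective at $a^n$ is $r^n - \rho$.

\emph{Step 1: the path $\rho$ is nondecreasing.} We fix a species, and write $a_i, w_i, r_i, \rho_i$ for the values of $a^n, w^n, r^n, \rho$ on the $i$-th interval. If $w_i = 0$ or $a_i = a_{i+1}$, then $\rho_i \le \rho_{i+1}$, because $w_i \le w_{i+1}$. Otherwise, we have $0 < a_i < a_{i+1}$. We can then raise $a_i$ slightly, or lower $a_{i+1}$ slightly, without leaving $\cA$. By minimality, we get $\rho_i \le r_i \le r_{i+1} \le \rho_{i+1}$. Hence $\rho \in \cQ_\infty^\cS$.

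\emph{Step 2: conclusion.} The optimality of $a^n$ gives $\la r^n - \rho, a - a^n \ra \ge 0$ for every step path $a \in \cA$ on our intervals. By taking local averages, this extends to every $a \in \cA$. We integrate the derivative of $\psi$ along the segment from $\rho$ to $r^n$, and use \eqref{e.gradient.A} to obtain
\begin{equation*}
\psi(r^n) - \psi(\rho) \ge \la a^n, r^n - \rho \ra = \la r, a^n \ra - \la w, \1 \ra.
\end{equation*}
By Step~1 and the definition of $\psi^\dagger$, we also have
\begin{equation*}
\psi(\rho) \ge \la w, \log \rho \ra - \psi^\dagger(w) = \la w^n, \log w^n \ra - \la w, \log a^n \ra - \psi^\dagger(w).
\end{equation*}
Adding these inequalities yields
\begin{equation*}
\la r, a^n \ra + c(a^n) \le \psi(r^n) + \la w, \log w \ra - \la w^n, \log w^n \ra.
\end{equation*}
Since $r^n \to r$ and $w^n \to w$ in $L^2$, the right-hand side tends to $\psi(r)$.
\end{proof}

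For $x,y \in \R_+^\cS$ and $\theta \in (0,1)$, the inequality of arithmetic and geometric means, applied to each monomial in \eqref{e.xi}, gives
\begin{equation}
\label{e.xi.geometric}
\xi(x^{1-\theta} y^\theta) \le (1-\theta) \xi(x) + \theta \xi(y).
\end{equation}

\begin{proposition}[Lower bound on the solution]
\label{p.subsolution}
For every $w \in \cW$, $t \ge 0$ and $q \in \cQ_2^\cS$, we have
\begin{equation*}
\min_{a \in \cA} \cK_{t,q}(w,a) \le f(t,q).
\end{equation*}
\end{proposition}

\begin{proof}
For $\ep > 0$, we consider the Lipschitz function
\begin{equation*}
g(t,q) := \min_{a \in \cA} \Big\{ \la q + \ep \1, a \ra + t \int_0^1 \xi(a) + c(a) \Big\}.
\end{equation*}
We claim that the minimizer is unique. If $a$ and $b$ are distinct minimizers, then $\sqrt{ab}$ belongs to~$\cA$. At this path, the function $c$ equals the average of $c(a)$ and $c(b)$. The term involving $\xi$ is at most the corresponding average, by \eqref{e.xi.geometric}. The linear term is strictly smaller than the average, because $q + \ep \1$ is positive. This is a contradiction.

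Let $p$ be the minimizer at $(t,q)$, and let $p_\theta$ be the one at $(t + \theta t', q + \theta r)$. By compactness, lower semicontinuity and uniqueness, $p_\theta$ converges to $p$ in $L^2$ as $\theta \downarrow 0$. Testing each of the two problems with the minimizer of the other, we find
\begin{equation*}
t' \int_0^1 \xi(p_\theta) + \la p_\theta, r \ra \le \frac{g(t + \theta t', q + \theta r) - g(t,q)}{\theta} \le t' \int_0^1 \xi(p) + \la p, r \ra.
\end{equation*}
Thus \eqref{e.directional} holds with $\gamma = \int_0^1 \xi(p)$, and $g$ is a subsolution by Lemma~\ref{l.classical}. Lemma~\ref{l.initial} gives $g(0,q) \le \psi(q + \ep \1) \le \psi(q) + \ep$. By the comparison principle,
\begin{equation*}
\min_{a \in \cA} \cK_{t,q}(w,a) \le g(t,q) \le f(t,q) + \ep,
\end{equation*}
and we let $\ep$ tend to zero.
\end{proof}

\subsection{Critical points}

\begin{proposition}[Critical values as minima]
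\label{p.critical}
Suppose that $\psi$ is geometrically convex, and let $(q',p)$ be a critical point of $\cJ_{t,q}$. Then $w := p q'$ belongs to $\cW$, and
\begin{equation*}
\min_{a \in \cA} \cK_{t,q}(w,a) = \cJ_{t,q}(q',p).
\end{equation*}
\end{proposition}

\begin{proof}
By \eqref{e.gradient.A}, we have $p \in \cA$, and hence $w \in \cQ_2^\cS$. The quantities $\la w, \log q' \ra$ and $\la w, \log p \ra$ are finite, and their sum is $\la w, \log w \ra$.

\emph{Step 1: the logarithmic tangent.} Let $r \in \cQ_2^\cS$ be bounded below by a positive constant, and let $r_\theta := (q')^{1-\theta} r^\theta$. Geometric convexity gives
\begin{equation*}
\psi(r) - \psi(q') \ge \frac{\psi(r_\theta) - \psi(q')}{\theta} = \int_0^1 \Big\la \dr_q \psi \big( q' + \eta (r_\theta - q') \big), \frac{r_\theta - q'}{\theta} \Big\ra \, \d \eta.
\end{equation*}
As $\theta \downarrow 0$, the quotient $(r_\theta - q')/\theta$ converges pointwise to $q' \log (r/q')$, which we take to be zero where $q'$ vanishes. It lies between this function and $r - q'$, and both are integrable. Since $\dr_q \psi$ is bounded, and continuous for the $L^1$ norm, dominated convergence gives
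\begin{equation*}
\psi(r) - \psi(q') \ge \la p, q' \log(r/q') \ra = \la w, \log r \ra - \la w, \log q' \ra.
\end{equation*}
The inequality between the outer terms extends to every $r \in \cQ_2^\cS$, by applying it to $r + \ep \1$ and letting $\ep \downarrow 0$. It is an equality at $r = q'$. Hence
\begin{equation*}
\psi^\dagger(w) = \la w, \log q' \ra - \psi(q') < \infty.
\end{equation*}
Substituting this into \eqref{e.def.K}, and using $\la w, \1 \ra = \la p, q' \ra$, we get $\cK_{t,q}(w,p) = \cJ_{t,q}(q',p)$.

\emph{Step 2: the path $p$ is a minimizer.} Let $a \in \cA$ be such that $\cK_{t,q}(w,a)$ is finite. Then $a_s > 0$ almost everywhere on $\{w_s > 0\}$. For every multi-index $k$, the inequality $e^y - 1 \ge y$ gives, pointwise on $[0,1)$,
\begin{equation*}
a^k - p^k \ge p^k \sum_{s \in \cS} k_s \log (a_s/p_s),
\end{equation*}
where the right-hand side is read as zero if $p^k = 0$. We apply this to each monomial of $x \mapsto q \cdot x + t \xi(x)$, all of whose coefficients are nonnegative. Since $q + t \nabla \xi(p) = q'$, we obtain
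\begin{equation*}
q \cdot (a - p) + t \big( \xi(a) - \xi(p) \big) \ge \sum_{s \in \cS} p_s \big( q_s + t \dr_s \xi(p) \big) \log (a_s/p_s) = \sum_{s \in \cS} w_s \log(a_s/p_s).
\end{equation*}
Integrating over $[0,1)$ yields $\cK_{t,q}(w,a) \ge \cK_{t,q}(w,p)$.
\end{proof}

\section{Identification of the limit}
\label{s.limit}

\subsection{Two bounds on the free energy}

The next proposition holds for arbitrary laws $\mu_s$. It is a combination of known results, some of which are stated for vector spins, so we explain how to transfer them. We first recall these results.

In a vector model, each of $n$ sites carries a spin in the unit ball of $\R^D$, and the spins are i.i.d.\ under the reference measure. The overlap is a $D$-by-$D$ matrix, the covariance is $n \Xi$ evaluated at the overlap for an entire function $\Xi$, and the paths $\mathbf q$ take values in the positive semidefinite matrices. The enriched free energy $\mathbf F_n(t,\mathbf q)$ is defined as in \eqref{e.def.FN}.
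\begin{enumerate}
\item[(i)] The sequence $\mathbf F_n(t,\mathbf q)$ converges for every $t \ge 0$ and every square-integrable path $\mathbf q$ \cite[Theorem~1.1]{CHI}.
\item[(ii)] Suppose that the spins take finitely many values, and let $\mathbf F_n^\nu$ be obtained by restricting the integral to the configurations with empirical measure $\nu$. For bounded $\mathbf q$, we have $\mathbf F_n = \min_\nu \mathbf F_n^\nu + o(1)$ \cite[(1.9)]{CHI}. Each $\mathbf F_n^\nu$ is Lipschitz and Fr\'echet differentiable, and $\dr_{\mathbf q} \mathbf F_n^\nu$ is a nondecreasing path \cite[Lemma~2.1]{CHI}. If $t > 0$ and $\mathbf q$ is $C^1$ with $\dot{\mathbf q} \succeq \ep \, \mathrm{Id}$, then by \cite[Proposition~3.1]{CHI},
\begin{equation*}
\Big| \dr_t \mathbf F_n^\nu - \int_0^1 \Xi(\dr_{\mathbf q} \mathbf F_n^\nu) \Big| \le C (n\ep)^{-1/3},
\end{equation*}
where $C$ depends only on $D$ and $\Xi$.
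\item[(iii)] In the multi-species setting, suppose that $\bar F_N$ converges pointwise on $\R_+ \times \cQ_1^\cS$. Then its limit at any $(t,q) \in \R_+ \times \cQ_2^\cS$ is the value of $\cJ_{t,q}$ at some critical point \cite[Theorem~1.2]{Chen}.
\end{enumerate}

\begin{proposition}[The limit is a critical value above $f$]
\label{p.bounds}
For every $t \ge 0$ and $q \in \cQ_2^\cS$, the sequence $\bar F_N(t,q)$ converges, and there exists a critical point $(q',p)$ of $\cJ_{t,q}$ such that
\begin{equation*}
f(t,q) \le \lim_{N \to \infty} \bar F_N(t,q) = \cJ_{t,q}(q',p).
\end{equation*}
\end{proposition}

\begin{proof}
By (iii) and the uniform Lipschitz bound in $q$, it suffices to prove the convergence and the first inequality for bounded $q$.

\emph{Step 1: rational proportions and finite supports.} Suppose that the $\mu_s$ are finitely supported, that $D \lambda_s$ is an integer for every $s$, and that $N = nD$ and $|I_{N,s}| = \lambda_s N$. We arrange the spins into $n$ vectors of length $D$, whose $d$-th coordinate is of species $s(d)$, and we divide these vectors by $\sqrt D$. This defines a vector model with
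\begin{equation*}
\Xi(A) := D \, \xi \Big( \Big( \sum_{d \, : \, s(d) = s} A_{dd} \Big)_{s \in \cS} \Big), \qquad \bar F_N(t,q) = \frac 1 D \mathbf F_n \big( t, D \operatorname{diag}(q_{s(1)},\ldots,q_{s(D)}) \big).
\end{equation*}
The convergence along $N = nD$ follows from (i).

We define $\bar F_N^\nu$ from $\mathbf F_n^\nu$ by the same relation. Its derivative in $q_s$ is the sum of the diagonal entries of $\dr_{\mathbf q} \mathbf F_n^\nu$ with $s(d) = s$. Since $|R_s| \le \lambda_s$, we have $\dr_q \bar F_N^\nu \in \cA$. The function $\Xi$ only depends on these sums, so (ii) gives
\begin{equation}
\label{e.residual}
\Big| \dr_t \bar F_N^\nu - \int_0^1 \xi(\dr_q \bar F_N^\nu) \Big| \le C (N\ep)^{-1/3}
\end{equation}
at every $C^1$ path whose slopes are all at least $\ep$. For fixed $N$, the derivatives of $\bar F_N^\nu$ are Gibbs averages of bounded functions of two replicas. By Gaussian interpolation, they are continuous in $q$ for the $L^1$ norm. Hence \eqref{e.residual} holds at every path of the form $q + \ep \iota$, where $q \in \cQ_2^\cS$ and $\iota_s(u) := u$. By Lemma~\ref{l.classical}, the function
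\begin{equation*}
(t,q) \mapsto \bar F_N^\nu(t, q + \ep \iota) + C t (N\ep)^{-1/3}
\end{equation*}
is a supersolution. Restricting the integral can only increase the free energy, so at $t = 0$ this function is at least $\bar F_N(0,q + \ep \iota) = \psi(q + \ep \iota) \ge \psi(q)$. The comparison principle yields, uniformly in $\nu$,
\begin{equation*}
f(t,q) \le \bar F_N^\nu(t,q) + \ep + C t (N\ep)^{-1/3}.
\end{equation*}
We take the minimum over $\nu$, use (ii), and let $N \to \infty$ and then $\ep \downarrow 0$. This gives $f \le \lim \bar F_N$.

\emph{Step 2: the general case.} For $\delta > 0$, we choose rational proportions $\lambda^\delta$ with $\sum_s |\lambda_s - \lambda_s^\delta| \le \delta$. We let $\mu_s^\delta$ be the image of $\mu_s$ under a map from $[-1,1]$ to a finite subset of $[-1,1]$ that moves each point by at most $\delta$. We denote by $\psi^\delta$, $f^\delta$ and $F^\delta$ the initial condition, the solution and the limit free energy of the corresponding model of Step~1.

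We couple the original model of size $N$ with this model of size $D \lfloor N/D \rfloor$, by matching as many spins of each species as possible through the rounding map. The covariances of the two Gaussian fields in \eqref{e.def.FN} then differ by at most $C_{t,q} (\delta + o(1)) N$. Each field is compensated by half of its variance, so Gaussian interpolation gives
\begin{equation}
\label{e.approximation}
\limsup_{N \to \infty} |\bar F_N(t,q) - F^\delta(t,q)| \le C_{t,q} \delta.
\end{equation}
As $\delta$ is arbitrary, the sequence $\bar F_N(t,q)$ converges.

The cascade overlap remains uniform under the averaged Gibbs measure \cite[Section~4]{CMvector}. The same interpolation for a single spin therefore gives $|\psi_{\mu_s}(r) - \psi_{\mu_s^\delta}(r)| \le 2 \delta |r|_{L^1}$ for every $r \in \cQ_1$. It follows that $\psi(q) \le \psi^\delta(q) + 3 \delta \la \1, q \ra$ on $\cQ_2^\cS$. Since $\sfH$ is Lipschitz, the function $f^\delta(t,q) + 3 \delta \la \1, q \ra + C \delta t$ is a supersolution, for a constant $C$ independent of $\delta$. By the comparison principle and Step~1,
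\begin{equation*}
f(t,q) \le F^\delta(t,q) + 3 \delta \la \1, q \ra + C \delta t.
\end{equation*}
We conclude by using \eqref{e.approximation} and letting $\delta \downarrow 0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t.formula}]
Let $(q',p)$ be the critical point given by Proposition~\ref{p.bounds}. Applying Propositions~\ref{p.bounds}, \ref{p.critical} and~\ref{p.subsolution} in this order, we get
\begin{align*}
f(t,q) \le \lim_{N \to \infty} \bar F_N(t,q) = \cJ_{t,q}(q',p) & = \min_{a \in \cA} \cK_{t,q}(pq',a) \\
& \le \sup_{w \in \cW} \min_{a \in \cA} \cK_{t,q}(w,a) \le f(t,q).
\end{align*}
All these quantities are therefore equal, and the supremum is attained at $w = pq'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Theorem~\ref{t.geometric}, each $\psi_{\mu_s}$ is geometrically convex. Hence so is $\psi$, and Theorem~\ref{t.formula} applies.
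\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.regular}]
For fixed $w$, the only terms of $\cK_{t,q}(w,a)$ that depend on $(t,q,a)$ are $-\la w, \log a \ra$ and monomials with nonnegative coefficients. As in \eqref{e.xi.geometric}, it is thus geometrically convex jointly in $(t,q,a)$. The set $\cA$ is stable under weighted geometric means, so this property is preserved by the minimum over $a$. It is also preserved by the maximum over $w$, and the first assertion follows from \eqref{e.formula}.

Let $L := \xi(1,\ldots,1)$, which bounds $|\xi|$ on $[-1,1]^\cS$. We have $|\dr_t f| \le L$, and $f$ is convex in $\log t$. Hence $\dr_t^2 f \ge - \dr_t f/t \ge -L/t$.

For the converse bound, we may assume that $q$ is bounded. We write $\bar F_N(t,q) = \Lambda(\sqrt{2t},t)$, where $\Lambda(\beta,t)$ is defined by \eqref{e.def.FN} with $\beta H_N$ in place of $\sqrt{2t} H_N$. The function $\Lambda$ is concave by H\"older's inequality, and a Gaussian integration by parts gives $|\dr_\beta \Lambda| \le 2 \beta L$. Therefore
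\begin{equation*}
\dr_t^2 \bar F_N(t,q) \le - (2t)^{-3/2} \, \dr_\beta \Lambda(\sqrt{2t},t) \le L/t.
\end{equation*}
This inequality passes to the limit in the sense of distributions. In particular, $\dr_t f(\cdot,q)$ is locally Lipschitz on $(0,\infty)$.
\end{proof}

\end{document}
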